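# Rogers–Ramanujan exact sequences for all untwisted affine Lie algebras and all highest weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Capparelli, Lepowsky and Milas derived the Rogers–Ramanujan recursion from a short exact sequence of level one principal subspaces for $\widehat{\mathfrak{sl}}_2$. We extend their theorem to every untwisted affine Lie algebra, every positive integral level and every dominant integral weight. The sequences give a finite system of $q$-difference equations that determines the characters of all principal subspaces, and they give monomial bases. We also prove the presentation of principal subspaces conjectured by Sadowski, in all untwisted types.

## 1. Known results and what is new

The principal subspace of a standard module $L(\Lambda)$ is $W(\Lambda)=U(\mathfrak n[t,t^{-1}])v_\Lambda$ [FS]. The main theorem of [CLM1] is the exact sequence
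$$0\to W(\Lambda_1)\to W(\Lambda_0)\to W(\Lambda_1)\to 0\tag{1}$$
for $\widehat{\mathfrak{sl}}_2$. The strongest later results known to me are the following.

* **Exact sequences and recursions.** Complete systems are known for $\mathfrak{sl}_2$ at all levels [CLM2] and for types $A,D,E$ at level one [C1, CalLM2]. Feigin, Feigin, Jimbo, Miwa and Mukhin obtained a complete system for $\mathfrak{sl}_3$ at all levels, using auxiliary modules [FFJMM]; see also [C2]. For $\mathfrak{sl}_n$ at higher level, Sadowski [S2] obtained sequences for certain weights supported on two nodes. Some of these are conditional and only right exact.
* **Presentations.** Sadowski [S2, §3] conjectured generators for the annihilator of $v_\Lambda$ for every $\Lambda$ in type $A$. Presentations are known for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ [FS, CalLM1, FFJMM, S1], for level one in types $A,D,E$ [CalLM2], and for $k\Lambda_0$ in all types [BK]. They are also known for rectangular weights $k_0\Lambda_0+k_j\Lambda_j$, with $\Lambda_j$ of level one, in simply laced types; see [S2, BK].
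* **Bases and characters.** Quasi-particle bases are known for vacuum and rectangular weights; see [G, BK] and the references there. In type $A$, [AKS] gives character formulas for a variant of the principal subspace with arbitrary highest weight.

Theorems A–D below have no restriction on the simple Lie algebra, the level or the weight. The main result is Theorem B.

Several ideas are borrowed. The semi-infinite Schubert viewpoint and the use of correlation functions come from [FS]. Reading relations from poles on normal Schubert varieties goes back to the Joseph–Polo–Mathieu presentation of Demazure modules; see [P, M]. The combinatorics is modelled on the alcove model [LP, LNS] and on Lusztig's generic length function. The new step is to attach a module to every alcove. We realize it through rounded-down $\mathbb Q$-divisors on Schubert varieties, and deduce exactness from Kawamata–Viehweg vanishing. No earlier theorem about principal subspaces is used.

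## 2. Statements

Let $\mathfrak g$ be a complex simple Lie algebra, with positive roots $\Phi^+$, simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$ and weight lattice $P$. Normalize long roots to have square length 2. Put $E=P\otimes\mathbb R$ and $p_\alpha=\langle p,\alpha^\vee\rangle$ for $p\in E$. Fix an integer level $k\ge1$ and put
$$k_\alpha=2k/(\alpha,\alpha).$$

Choose root vectors with $[x_\alpha,x_{-\alpha}]=\alpha^\vee$. Let $\mathfrak n=\bigoplus_{\alpha>0}\mathbb Cx_\alpha$ and $U=U(\mathfrak n[t,t^{-1}])$. The element $x_\alpha(j)=x_\alpha\otimes t^j$ has *charge* $\alpha$ and *degree* $-j$.

Affine weights are taken modulo $\delta$. For $\lambda\in P$, the weight $\lambda+k\Lambda_0$ is an extremal weight of a unique standard module of level $k$. Let $v_\lambda$ be a corresponding extremal vector and put $W(\lambda)=Uv_\lambda$. If $\Lambda=\lambda+k\Lambda_0$ is dominant, this is $W(\Lambda)$.

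### Alcove modules

An *alcove* is a connected component of the complement in $E$ of the hyperplanes $p_\alpha\in\mathbb Z$. It has the form
$$A=\{p:\ a_\alpha-1<p_\alpha<a_\alpha\text{ for all }\alpha\in\Phi^+\},\qquad a_\alpha=a_\alpha(A)\in\mathbb Z .$$
For $\lambda\in P$, let $A_\lambda$ be the alcove with $a_\alpha=\lambda_\alpha$.

Given an alcove $A$, write
$$a_\alpha=n_\alpha k_\alpha-m_\alpha,\qquad n_\alpha\in\mathbb Z,\quad 1\le m_\alpha\le k_\alpha .$$
Let $I(A)\subset U$ be the left ideal generated by the following elements, for all $\alpha\in\Phi^+$:

* **(R1)** $x_\alpha(j)$ for $j>-n_\alpha$;
* **(R2)** $x_\alpha(-n_\alpha)^{m_\alpha+1}$;
* **(R3)** $R_\alpha^{(i)}=\sum x_\alpha(-n_\alpha-i_0)\cdots x_\alpha(-n_\alpha-i_{k_\alpha})$ for $i\ge0$, summed over nonnegative integers with $i_0+\dots+i_{k_\alpha}=i$.

The elements (R3) are the coefficients of the current $x_\alpha(z)^{k_\alpha+1}$, truncated using (R1). Let $I^\circ(A)\subset I(A)$ be the left ideal generated by (R1) for all $\alpha$, by (R2) only when $m_\alpha<k_\alpha$, and by (R3) only for simple $\alpha$. Put $W(A)=U/I(A)$, with cyclic vector $v_A$.

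**Theorem A (presentation).** *For every alcove $A$ we have $I(A)=I^\circ(A)$. For every $\lambda\in P$, the annihilator of $v_\lambda$ in $U$ is $I(A_\lambda)$. Thus $W(A_\lambda)\cong W(\lambda)$.*

In particular, suppose $\Lambda=\lambda+k\Lambda_0$ is dominant. The annihilator of $v_\Lambda$ is then generated by $\mathfrak n[t]$, the powers $x_\alpha(-1)^{k_\alpha+1-\lambda_\alpha}$ for $\alpha\in\Phi^+$, and the truncated coefficients of $x_{\alpha_i}(z)^{k_{\alpha_i}+1}$. Indeed, these generate an ideal between $I^\circ(A_\lambda)$ and $I(A_\lambda)$. In type $A$ this is the presentation conjectured in [S2].

### The exact sequences

A *crossing* $A\to B$ with root $\alpha\in\Phi^+$ is a pair of alcoves sharing a facet, with $a_\alpha(B)=a_\alpha(A)+1$. Its *data* are $(n,m)=(n_\alpha(A),m_\alpha(A))$. Put
$$\ell_k(A)=\sum_{\gamma\in\Phi^+}\big\lceil a_\gamma(A)/k_\gamma\big\rceil .$$
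Call the crossing *active* if $\ell_k(A+m\alpha)=\ell_k(B)+1$.

**Theorem B (main theorem).** *Let $A\to B$ be a crossing with root $\alpha$ and data $(n,m)$. If it is active, there is an exact sequence of $U$-modules*
$$0\longrightarrow W(A+m\alpha)\longrightarrow W(A)\longrightarrow W(B)\longrightarrow0,$$
*with maps $v_{A+m\alpha}\mapsto x_\alpha(-n)^m v_A$ and $v_A\mapsto v_B$. Otherwise $W(A)=W(B)$. Every crossing whose root is simple is active.*

For $\xi\in E$ with $(\xi,\alpha)\in\mathbb Z$ for all roots $\alpha$, let $\tau_\xi$ be the automorphism $x_\alpha(j)\mapsto x_\alpha(j-(\xi,\alpha))$ of $U$. The definitions give
$$\tau_\xi I(A)=I(A+k\xi),\qquad \tau_\xi I^\circ(A)=I^\circ(A+k\xi).\tag{2}$$
Translation by $k\xi$ also preserves activity. So, up to these twists, there are finitely many modules and finitely many sequences at each level.

### Recursions and bases

Grade $W(A)$ by charge $\nu$ and degree $d$, with $v_A$ in bidegree $(0,0)$. By (R1) and the PBW theorem, the character
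$$\chi_A=\sum_{\nu,d}\dim W(A)_{\nu,d}\,z^\nu q^d$$
lies in $\mathcal R=\mathbb C((q))[[z_1,\dots,z_r]]$, where $z_i=z^{\alpha_i}$. Write $\chi(\lambda)=\chi_\lambda=\chi_{A_\lambda}$.

For a crossing $c$ with root $\alpha$, define an operator $T_c$ on functions $\psi:P\to\mathcal R$ by
$$(T_c\psi)(\lambda)=\begin{cases}z^{m\alpha}q^{mn}\,\psi(\lambda+m\alpha)&\text{if the translate }\lambda+c\text{ is active, with data }(n,m),\\0&\text{otherwise.}\end{cases}$$
For each $i$ choose successive crossings $c_{i,1},\dots,c_{i,l_i}$ leading from $A_0$ to $A_{\omega_i}$. A generic segment $[p,p+\omega_i]$ with $p\in A_0$ provides them.

**Theorem C (complete recursions).** *For all $\lambda\in P$ and $1\le i\le r$,*
$$\chi(\lambda+\omega_i)=\big((1-T_{c_{i,l_i}})\cdots(1-T_{c_{i,1}})\chi\big)(\lambda),\qquad 
\chi(\lambda+k_{\alpha_i}\omega_i)=\chi(\lambda)\big|_{z_i\mapsto qz_i}.\tag{3}$$
*The function $\chi$ is the only solution $P\to\mathcal R$ of (3) whose values all equal $1$ at $z=0$.*

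By its second equation, (3) reduces to a finite system in $\prod_i k_{\alpha_i}$ unknown series. It involves only the subspaces $W(\lambda)$ of standard modules.

Now fix an infinite chain $A_0=B_0\to B_1\to\cdots$ with $a_\alpha(B_j)\to\infty$ for every $\alpha$. A generic ray in a regular dominant direction provides one. Let $c_j$ be the crossing $B_{j-1}\to B_j$ and $\gamma_j$ its root.

A sequence $1\le j_1\le\dots\le j_b$, with $b\ge0$, is *$\lambda$-admissible* if the following procedure succeeds. Start with $\lambda^{(0)}=\lambda$. At step $i$, require that $\lambda^{(i-1)}+c_{j_i}$ be active, call its data $(n_i,m_i)$, and put $\lambda^{(i)}=\lambda^{(i-1)}+m_i\gamma_{j_i}$.

**Theorem D (monomial bases).** *The vectors*
$$x_{\gamma_{j_b}}(-n_b)^{m_b}\cdots x_{\gamma_{j_1}}(-n_1)^{m_1}v_\lambda ,$$
*indexed by the $\lambda$-admissible sequences, form a basis of $W(\lambda)$.*

### Examples

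For $\mathfrak{sl}_2$, identify $P$ with $\mathbb Z$. For $0\le a<k$, Theorems A and B give
$$0\to W(2k-a)\to W(a)\to W(a+1)\to0 .$$
Hence $\chi_a(z)=\chi_{a+1}(z)+(zq)^{k-a}\chi_{k-a}(qz)$, which are the Rogers–Selberg recursions.

For $k=1$, use (2) to identify $W(2)$ with the twist of $W(1)$. The two maps become $uv_{\Lambda_1}\mapsto\tau_{\alpha/2}(u)x_\alpha(-1)v_{\Lambda_0}$ and $uv_{\Lambda_0}\mapsto uv_{\Lambda_1}$. These are exactly the maps $e^{\alpha/2}$ and $o(e^{\alpha/2})$ of (1). Theorem D for $\lambda=0$ gives $n_i=j_i+2(i-1)$, which is the difference-two basis.

For $\mathfrak{sl}_3$ and $k=2$, write an alcove as $(a_{\alpha_1},a_{\alpha_2},a_{\alpha_1+\alpha_2})$. Both crossings $(0,1,1)\to(1,1,1)\to(1,1,2)$ are active, with kernels $W(4,-1,3)$ and $W(2,2,3)$. The crossing $(2,2,3)\to(2,2,4)$ is inactive. Therefore
$$\chi_{\omega_2}(z_1,z_2)=\chi_{\omega_1+\omega_2}(z_1,z_2)+z_1^2q^2\chi_{\omega_2}(q^2z_1,q^{-1}z_2)+z_1z_2q\,\chi_0(qz_1,qz_2).$$
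The kernel of $W(\omega_2)\to W(\omega_1+\omega_2)$ has two minimal charges, $2\alpha_1$ and $\alpha_1+\alpha_2$. So it is not generated by one homogeneous vector. This is why Theorem B uses all alcoves and not only the $A_\lambda$.

## 3. Rational divisors on affine Schubert varieties

### Standard facts

Let $G$ be the simply connected group of $\mathfrak g$, let $N_+=\exp\mathfrak n$, and put
$$\mathcal U=\{g\in G(\mathbb C[[t]]):g(0)\in N_+\}.$$
Write $e_\alpha(a)=\exp(x_\alpha\otimes a)$. For a real root $\beta=\alpha+j\delta$ and $s\in\mathbb C$, put $e_\beta(s)=e_\alpha(st^j)$.

For $w$ in the affine Weyl group, let $\dot w$ be the corresponding point of the affine flag variety. Put $X_w^\circ=\mathcal U\dot w$ and $X_w=\overline{X_w^\circ}$, and let $\operatorname{Inv}(w)=\{\beta>0:w^{-1}\beta<0\}$. Write $y\lessdot w$ for a Bruhat cover. Let $\hat P=P\oplus\mathbb Z\Lambda_0$, and let $\hat\rho\in\hat P$ take the value 1 on every affine simple coroot.

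We use the following published results. For (S1)–(S3) see [K, Chapters 6–8], in particular 8.1.2, 8.1.26 and 8.2.2. For (S4) see [L, §9.1].

**(S1)** $X_w$ is a normal projective variety of dimension $\ell(w)$, and it is the disjoint union of the $X_y^\circ$ with $y\le w$. The stabilizer of $\dot w$ in $\mathcal U$ is the subgroup attached to the positive roots outside $\operatorname{Inv}(w)$. Also $X_w^\circ=\prod_{\beta\in\operatorname{Inv}(w)}e_\beta(\mathbb C)\,\dot w$, with the product in any order.

**(S2)** There are equivariant line bundles $\mathcal L(\Lambda)$ for $\Lambda\in\hat P$, multiplicative in $\Lambda$. They are ample on $X_w$ for regular dominant $\Lambda$. For dominant $\Lambda$, the space $H^0(X_w,\mathcal L(\Lambda))$ is dual to the Demazure module spanned by $\mathcal Uv_{w\Lambda}\subset L(\Lambda)$. For $\beta\in\operatorname{Inv}(w)$, the curve $s\mapsto e_\beta(s)\dot w$ closes up to a $\mathbb P^1$, whose point at infinity corresponds to $s_\beta w$. On it $\mathcal L(\Lambda)$ has degree $-\langle w\Lambda,\beta^\vee\rangle$.

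**(S3)** A reduced word $w=s_{i_1}\cdots s_{i_l}$ gives the Bott–Samelson resolution $\pi:Z\to X_w$. It is an isomorphism over $X_w^\circ$, with simple normal crossing boundary $Z_1+\dots+Z_l$, and
$$K_Z\sim-\textstyle\sum_j Z_j-\pi^*\mathcal L(\hat\rho).$$
The divisor $Z_j$, with boundary components $Z_i\cap Z_j$, is the Bott–Samelson variety of the word with its $j$th letter deleted. The roots $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ enumerate $\operatorname{Inv}(w)$. If $s_{\beta_j}w\lessdot w$, then $Z_j$ resolves $X_{s_{\beta_j}w}$. Otherwise $Z_j$ is contracted.

**(S4)** (Kawamata–Viehweg.) Let $D$ be a nef and big $\mathbb Q$-divisor with simple normal crossing support on a smooth complex projective variety $Z$. Then $H^1(Z,K_Z+\lceil D\rceil)=0$.

### The spaces $F_w(\mu)$

For $\mu\in\hat P\otimes\mathbb Q$ put
$$\widetilde D_w(\mu)=-\sum_j\langle\mu,\beta_j^\vee\rangle Z_j,\qquad D_w(\mu)=-\sum_{s_\beta w\lessdot w}\langle\mu,\beta^\vee\rangle X_{s_\beta w},$$
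where $\beta$ is always taken positive.

On $X_w^\circ$ the bundle $\mathcal L(\Lambda)$ has a nowhere vanishing $\mathcal U$-invariant section $\sigma_w$, unique up to a scalar. By Chevalley's formula, its divisor on $Z$ is $\widetilde D_w(w\Lambda)$.

We recall the reason. By multiplicativity we may take $\Lambda$ dominant. On the product of minimal parabolic subgroups that defines $Z$, the section $\sigma_w$ is the coefficient of $v_{w\Lambda}$ in $g_1\cdots g_lv_\Lambda$. Put $w'=s_{i_1}w$. All weights of $g_2\cdots g_lv_\Lambda$ are $\ge w'\Lambda$, and $w'\Lambda$ is at the top of its $\alpha_{i_1}$-string. So only the $v_{w'\Lambda}$-component contributes. The coefficient of $v_{w\Lambda}$ in $g_1v_{w'\Lambda}$ is an $SL_2$ matrix coefficient with divisor $-\langle w\Lambda,\beta_1^\vee\rangle Z_1$. Induction on $l$ gives the formula.

It follows that $D_w(\mu)$ is $\mathbb Q$-Cartier of class $\mathcal L(w^{-1}\mu)$, with pullback $\widetilde D_w(\mu)$. Define
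$$F_w(\mu)=H^0\big(X_w,\lfloor D_w(\mu)\rfloor\big)=H^0\big(Z,\lfloor\widetilde D_w(\mu)\rfloor\big)\subset\mathbb C[X_w^\circ].$$
The two spaces agree because $\operatorname{div}f+D_w(\mu)$ is effective exactly when its pullback is. The space $F_w(\mu)$ is $\mathcal U$-stable.

If $\Lambda=w^{-1}\mu$ is dominant and integral, (S2) gives
$$F_w(\mu)=\{\,g\dot w\mapsto\phi(gv_{w\Lambda})\ :\ \phi\in L(\Lambda)^*\}.\tag{4}$$

**Lemma 1.** *Suppose $w^{-1}\mu$ is dominant. For $f\in F_w(\mu)$, $g\in\mathcal U$ and a positive real root $\beta$,*
$$\deg_s f(ge_\beta(s)\dot w)\le\max(0,-\langle\mu,\beta^\vee\rangle).$$

*Proof.* For integral $\mu$ this follows from (4), because $v_{w\Lambda}$ is extremal. In general, choose $M\ge1$ with $M\mu$ integral and apply the integral case to $f^M\in F_w(M\mu)$. ∎

**Lemma 2.** *Let $y=s_\beta w\lessdot w$. Suppose $f\in\mathbb C[X_w^\circ]$ has pole order at most $m\in\mathbb Z$ along $X_y$. Then*
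$$f^{[m]}(g\dot y)=\lim_{s\to\infty}s^{-m}f(ge_\beta(s)\dot w)\qquad(g\in\mathcal U)$$
*is a well-defined regular function on $X_y^\circ$. It is zero exactly when the pole order is less than $m$.*

*Consequently, if $S\subset\mathcal U$ satisfies $S\dot y=X_y^\circ$ and $f\neq0$, the pole order of $f$ along $X_y$ equals $\max_{g\in S}\deg_sf(ge_\beta(s)\dot w)$.*

*Proof.* Since $\beta^\vee$ is conjugate to a simple coroot, there is $\kappa\in\hat P$ with $\langle\kappa,\beta^\vee\rangle=-m$. Let $\sigma_w$ and $\sigma_y$ be the invariant sections of $\mathcal L(w^{-1}\kappa)$ on the two cells. Then $\sigma_w$ has order $m$ along $X_y$.

By normality, $f\sigma_w$ is regular on the open set $X_w^\circ\cup X_y^\circ$. Its restriction to $X_y^\circ$ is $f'\sigma_y$ with $f'$ regular. Moreover $f'=0$ exactly when the pole order is less than $m$.

The bundle has degree $m$ on the curve in (S2). So $s^m\sigma_w(e_\beta(s)\dot w)$ has a nonzero limit as $s\to\infty$, and we normalize $\sigma_y(\dot y)$ to be this limit. Evaluating $f\sigma_w$ along the translate of the curve by $g$, and using invariance, gives $f'=f^{[m]}$. ∎

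**Lemma 3.** *Let $y=s_\beta w\lessdot w$. Suppose that $w^{-1}\mu$ is dominant and $m=-\langle\mu,\beta^\vee\rangle\in\mathbb Z$. Suppose also that some $\eta\in\hat P\otimes\mathbb Q$ satisfies $\langle\eta,\beta^\vee\rangle>0$, and $\langle\eta,\gamma^\vee\rangle<0$ for every other $\gamma\in\operatorname{Inv}(w)$ with $\langle\mu,\gamma^\vee\rangle\in\mathbb Z$. Then $f\mapsto f^{[m]}$ maps $F_w(\mu)$ onto $F_y(s_\beta\mu)$.*

*Proof.* Let $\beta=\beta_j$. Take $\kappa$ as in Lemma 2 and put $\mu_0=\mu-\kappa$, so that $s_\beta\mu_0=\mu_0$. Consider
$$\mathcal M=\pi^*\mathcal L(w^{-1}\kappa)\otimes\mathcal O_Z\big(\lfloor\widetilde D_w(\mu_0)\rfloor\big)\cong\mathcal O_Z\big(\lfloor\widetilde D_w(\mu)\rfloor\big).$$
Its space of sections is $F_w(\mu)\sigma_w$.

The divisor $\widetilde D_w(\mu_0)$ does not involve $Z_j$. The roots of the shortened word are $\beta_i$ for $i<j$ and $s_\beta\beta_i$ for $i>j$. Since the boundary has simple normal crossings,
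$$\lfloor\widetilde D_w(\mu_0)\rfloor\big|_{Z_j}=\lfloor\widetilde D_y(\mu_0)\rfloor .$$
Also $w^{-1}\kappa=y^{-1}s_\beta\kappa$. Hence $H^0(Z_j,\mathcal M)=F_y(s_\beta\mu)\sigma_y$. By the proof of Lemma 2, restriction to $Z_j$ is the map $f\mapsto f^{[m]}$. It remains to show that $H^1(Z,\mathcal M(-Z_j))=0$.

Put $\mu'=\mu+\varepsilon\eta$, with $\varepsilon>0$ small and rational. By the hypothesis on $\eta$, no coefficient of $\widetilde D_w(\mu')$ is an integer, and
$$\lfloor\widetilde D_w(\mu)\rfloor-Z_j=\lfloor\widetilde D_w(\mu')\rfloor=\lceil\widetilde D_w(\mu')\rceil-\sum_iZ_i\ \sim\ K_Z+\lceil\widetilde D_w(\mu'+w\hat\rho)\rceil .$$
For small $\varepsilon$ the weight $w^{-1}\mu'+\hat\rho$ is regular dominant. So $\widetilde D_w(\mu'+w\hat\rho)$ is the birational pullback of an ample $\mathbb Q$-divisor, hence nef and big. Now apply (S4). ∎

## 4. Comparison with the ideals $I(A)$

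For $p\in E$ put $\hat p=p+k\Lambda_0$. Then
$$\langle\hat p,(\alpha+j\delta)^\vee\rangle=p_\alpha+jk_\alpha .$$
The affine Weyl group acts on $E$ through $p\mapsto\hat p$. It permutes simply transitively the *$k$-alcoves*, which are the regions cut out by the hyperplanes $p_\alpha\in k_\alpha\mathbb Z$. Let $C_0=\{0<p_\alpha<k_\alpha\text{ for all }\alpha\in\Phi^+\}$. Then $\operatorname{Inv}(w)$ consists of the positive real roots that are negative on $wC_0$.

Call $w$ *antidominant* if $p_\alpha<0$ on $wC_0$ for all $\alpha\in\Phi^+$. Equivalently, $s_iw<w$ for $1\le i\le r$. In this case every inversion of $w$ is a root of $\mathfrak n[t]$. So $H=N_+(\mathbb C[[t]])$ acts transitively on $X_w^\circ$.

For antidominant $w$, $\alpha\in\Phi^+$, $c\in t\mathbb C[[t]]$ and $s\in\mathbb C$, we have
$$e_{-\alpha}(c)\,e_\alpha(s)\,\dot w=e_\alpha\Big(\frac{s}{1+sc}\Big)\dot w .\tag{5}$$
This follows from the identity
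$$\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&s\\0&1\end{pmatrix}=\begin{pmatrix}1&\frac s{1+sc}\\0&1\end{pmatrix}\begin{pmatrix}(1+sc)^{-1}&0\\c&1+sc\end{pmatrix},$$
whose last factor fixes $\dot w$ by (S1).

**Lemma 4.** *Let $w$ be antidominant and $y=s_\beta w\lessdot w$. Then either $\beta\in\{\alpha_1,\dots,\alpha_r\}$, or $y$ is antidominant and $\beta+\delta\notin\operatorname{Inv}(w)$.*

*Proof.* Suppose $s_iy>y$ for some $1\le i\le r$. The lifting property of the Bruhat order gives $y\le s_iw$. The lengths agree, so $y=s_iw$ and $\beta=\alpha_i$.

Otherwise $y$ is antidominant. Write $\beta=\alpha+j\delta$ and $\zeta=p_\alpha/k_\alpha$. Then $wC_0$ lies in a strip $-i-1<\zeta<-i$ with $i\ge j$. So $yC_0$ lies in the strip $i-2j<\zeta<i-2j+1$, and therefore $i-2j<0$.

Reflect $wC_0$ successively in the walls $\zeta=-i,\,-i+1,\dots,\,i-2j$. Each wall separates the current $k$-alcove from $C_0$, so each reflection lowers the length. The product of these $2(i-j)+1$ reflections is $s_\beta$. Since $y\lessdot w$, we get $i=j$. This says that $\beta+\delta\notin\operatorname{Inv}(w)$. ∎

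The next lemma handles the covers $s_iw\lessdot w$.

**Lemma 5.** *Fix a root $\alpha$ and an integer $a_\alpha<0$. Write $K=k_\alpha$, $m=m_\alpha$, $d=-n_\alpha\ge0$ and $x=x_\alpha$. Let $M$ be the quotient of $\mathbb C[x(j):j\in\mathbb Z]$ by (R1)–(R3) for this root. For $a=\sum_{j\ge0} a_jt^j$ put $x[a]=\sum_{j=0}^d a_jx(j)$. Then for every $c\in t\mathbb C[[t]]$ and every $b\ge0$, the polynomial $x[s/(1+sc)]^b\in M[s]$ has degree at most $Kd+m=-a_\alpha$.*

*Proof.* Put $x(z)=\sum_{j\le d}x(j)z^{-j-1}\in M((z))$. By (R3), $x(z)^i=0$ for $i>K$. By (R2), $x(z)^i$ has a pole of order at most $id+\min(i,m)$. So every power of $x(z)$ has a pole of order at most $Kd+m$.

Let $\phi$ be a linear form on $M$ supported in a single bidegree. Then
$$\Psi(z_1,\dots,z_b)=\phi\big(x(z_1)\cdots x(z_b)\big)$$
is a Laurent polynomial.

The assertion is a closed condition on $c \bmod t^{d+1}$, so we may assume $c'(0)\ne0$. Truncate $c$ and add a generic multiple of a high power of $t$. In this way we may assume that $c$ is a polynomial with simple roots. We may also take its degree so large that, for $s\ne0$, the function $\Psi/(1+sc(z_i))$ has no residue at $z_i=\infty$.

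For large $s$, let $\zeta_0,\zeta_1,\dots$ be the roots of $1+sc$. They are simple. The residue theorem in each variable gives
$$\phi\Big(x\Big[\frac s{1+sc}\Big]^b\Big)=\operatorname*{Res}_{z_1=0}\cdots\operatorname*{Res}_{z_b=0}\ \Psi\prod_{i=1}^b\frac{s}{1+sc(z_i)}=(-1)^b\sum_{i_1,\dots,i_b}\frac{\Psi(\zeta_{i_1},\dots,\zeta_{i_b})}{c'(\zeta_{i_1})\cdots c'(\zeta_{i_b})}.$$
As $s\to\infty$, one root satisfies $\zeta_0\sim-1/(c'(0)s)$, and the others have finite nonzero limits. Every $c'(\zeta_i)$ has a nonzero limit.

By the first paragraph, setting any subset of the variables of $\Psi$ equal to $z$ produces a pole in $z$ of order at most $Kd+m$. Hence each summand is $O(|s|^{Kd+m})$. Since $\phi$ was arbitrary, the lemma follows. ∎

A *pair* $(p,w)$ consists of a rational point $p\in E$ and an element $w$ with $p\in\overline{wC_0}$. Thus $w^{-1}\hat p$ is dominant. Let $A(p)$ be the alcove with $a_\alpha=\lceil p_\alpha\rceil$; it contains $p-\varepsilon\sum_i\omega_i$ for small $\varepsilon>0$. Call the pair *deep* if all $a_\alpha<0$. In that case $w$ is antidominant and all $n_\alpha\le0$.

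For antidominant $w$, pair $U(\mathfrak n[t])$ with $\mathbb C[X_w^\circ]$ by
$$\langle Y_1\cdots Y_b,f\rangle=\partial_{s_1}\cdots\partial_{s_b}\,f\big(\exp(s_1Y_1)\cdots\exp(s_bY_b)\dot w\big)\Big|_{s_1=\dots=s_b=0}.$$
For a deep pair, define
$$J(p,w)=\{u\in U(\mathfrak n[t]):\ \langle u,f\rangle=0\text{ for all }f\in F_w(\hat p)\}.$$
This is a left ideal, because $F_w(\hat p)$ is $H$-stable.

**Proposition 6.** *Let $(p,w)$ be deep and let $A=A(p)$.*

*(a) $J(p,w)$ contains the generators (R1) and (R2) of $I(A)$, and the generators $R_\alpha^{(i)}$ with $i\le-n_\alpha$.*

*(b) $J(p,w)\subset I(A)$. If $p\in A$, then $J(p,w)\subset I^\circ(A)$.*

*Proof.* (a) Fix $\alpha$ and use the notation $K,m,d$ of Lemma 5. Let $f\in F_w(\hat p)$. Degrees are integers, so Lemma 1 gives, for $j\ge0$,
$$\deg_sf(e_\alpha(st^j)\dot w)\le\max\big(0,(d-j)K+m\big).$$
This yields (R1) and (R2).

Next apply Lemma 1 with $\beta=\alpha$ and $g=e_{-\alpha}(-\zeta t)$, where $\zeta\in\mathbb C$. By (5) and (R1), the polynomial
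$$f\Big(e_\alpha\Big(\frac s{1-s\zeta t}\Big)\dot w\Big)=\sum_{b\ge0}\frac1{b!}\Big\langle\Big(\sum_{j=0}^d s^{j+1}\zeta^jx_\alpha(j)\Big)^b,f\Big\rangle$$
has degree at most $Kd+m$ in $s$.

Let $0\le i\le d$ and put $h=(K+1)d-i$. The coefficient of $\zeta^hs^{h+K+1}$ is $\langle R_\alpha^{(i)},f\rangle/(K+1)!$. It vanishes because $h+K+1>Kd+m$.

(b) Let $I'=I^\circ(A)$ if $p\in A$, and $I'=I(A)$ otherwise. Let $v$ be the cyclic vector of $U/I'$. Let $V$ be the quotient of $U(\mathfrak n[t])v$ by all charges of height above some fixed bound. By (R1), $V$ is a finite-dimensional nilpotent module over a truncation of $\mathfrak n[t]$. So $H$ acts on $V$.

For $\phi\in V^*$ put $f(h\dot w)=\phi(hv)$, where $h\in H$. We check that this is well defined. If a root $\alpha+j\delta$ of $\mathfrak n[t]$ is not an inversion, then
$$a_\alpha+jk_\alpha\ge p_\alpha+jk_\alpha\ge0 .$$
So $j>-n_\alpha$ and $x_\alpha(j)v=0$. Hence the stabilizer of $\dot w$ in $H$ fixes $v$, and $f\in\mathbb C[X_w^\circ]$.

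We claim that $f\in F_w(\hat p)$. Let $y=s_\beta w\lessdot w$, with $\beta=\alpha+j\delta$. We must bound the pole order of $f$ along $X_y$ by $-p_\alpha-jk_\alpha$, which is nonnegative. Lemma 4 leaves two cases.

*Case 1: $\beta=\alpha$ is simple.* Each inversion of $y=s_\alpha w$ is either a root of $\mathfrak n[t]$ or of the form $-\alpha+i\delta$ with $i\ge1$. So $X_y^\circ=H\,e_{-\alpha}(t\mathbb C[[t]])\,\dot y$. By (5),
$$f\big(he_{-\alpha}(c)e_\alpha(s)\dot w\big)=\phi\big(h\exp(x_\alpha[s/(1+sc)])\,v\big).$$
The ideal $I'$ contains (R1)–(R3) for $\alpha$. (If $m_\alpha=k_\alpha$, then (R2) is $R^{(0)}_\alpha$.) By Lemma 5, the degree in $s$ is at most $-a_\alpha\le-p_\alpha$. Lemma 2 gives the required bound.

*Case 2: $y$ is antidominant and $\beta+\delta\notin\operatorname{Inv}(w)$.* Now $X_y^\circ=H\dot y$. By Lemma 2, it suffices to bound the degree in $s$ of $\exp(sx_\alpha(j))v$. Since $p_\alpha+(j+1)k_\alpha\ge0$, we have $j\ge-n_\alpha$.

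If $j>-n_\alpha$, the degree is 0 by (R1). If $j=-n_\alpha$, then (R2) bounds it by $m_\alpha\le-p_\alpha-jk_\alpha$. This instance of (R2) lies in $I'$. Indeed, if $p\in A$, then $a_\alpha>p_\alpha\ge(n_\alpha-1)k_\alpha$, so $m_\alpha<k_\alpha$.

This proves the claim. For $u\in J(p,w)$ we therefore have $\phi(uv)=\langle u,f\rangle=0$. This holds for every $\phi$ and every height bound, so $u\in I'$. ∎

Let $\xi\in E$ be the sum of the positive coroots, so that $(\xi,\alpha)>0$ for $\alpha\in\Phi^+$. For $u\in U$ put $u_N=\tau_{-N\xi}(u)$. Given any pair $(p,w)$, translate both $p$ and $wC_0$ by $-Nk\xi$. For large $N$ the translated pair is deep. Let $J_N(p,w)$ be its ideal.

**Proposition 7.** *Let $(p,w)$ be a pair and $u\in U$. For all sufficiently large $N$, we have $u_N\in U(\mathfrak n[t])$ and*
$$u\in I(A(p))\iff u_N\in J_N(p,w).$$
*Moreover, $I(A)=I^\circ(A)$ for every alcove $A$.*

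*Proof.* The first assertion is clear. Suppose $u\in I(A(p))$. Then $u$ is a finite sum of products $u'R$, with $R$ one of the generators. For large $N$, each $u'_N$ lies in $U(\mathfrak n[t])$, and each $R_N$ lies in $J_N(p,w)$ by Proposition 6(a). Hence $u_N\in J_N(p,w)$.

The converse follows from Proposition 6(b) and (2). If we choose $p\in A$, the same two steps show that $u\in I(A)$ implies $u\in I^\circ(A)$. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

The equality $I(A)=I^\circ(A)$ is part of Proposition 7.

Let $\lambda\in P$ and choose a pair $(\lambda,w)$. Then $A(\lambda)=A_\lambda$. By (4), $J_N(\lambda,w)$ is the annihilator of $v_{\lambda-Nk\xi}$ in $U(\mathfrak n[t])$.

Since $\xi$ lies in the coroot lattice, translation by $-Nk\xi$ belongs to the affine Weyl group. It is implemented on the standard module by an invertible operator that conjugates $u$ to $u_N$. This operator sends $v_\lambda$ to a nonzero multiple of $v_{\lambda-Nk\xi}$. So for large $N$,
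$$uv_\lambda=0\iff u_N\in J_N(\lambda,w)\iff u\in I(A_\lambda).\qquad∎$$

### Proof of Theorem B

**The cokernel.** We have
$$I(B)=I(A)+Ux_\alpha(-n)^m.\tag{6}$$
Only the generators for the root $\alpha$ change. If $m>1$, the pair $(n_\alpha,m_\alpha)$ for $B$ is $(n,m-1)$, and (6) is immediate.

If $m=1$, that pair is $(n+1,k_\alpha)$. Then (R1) acquires the element $x_\alpha(-n)$. Modulo this element, the nonzero relations (R3) for $A$ are exactly those for $B$. Finally, (R2) for $B$ is the first of its relations (R3). This proves (6).

**Setup.** Put $\beta=\alpha-n\delta$ and $A'=A+m\alpha$. On $E$, the element $s_\beta$ is the reflection in $p_\alpha=nk_\alpha$. The alcove $B$ is the reflection of $A$ in $p_\alpha=nk_\alpha-m$. Hence $A'=s_\beta B$.

**Simple roots give active crossings.** For $p^+\in B$ we have $\ell_k(B)=\sum_{\gamma>0}\lceil(p^+,\gamma)/k\rceil$, and
$$(s_\beta p^+,\gamma)/k=(p^+,s_\alpha\gamma)/k+n\langle\gamma,\alpha^\vee\rangle .$$
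In passing from $B$ to $A'$, the term $\gamma=\alpha$ rises from $n$ to $n+1$. If $\alpha$ is simple, then $s_\alpha$ permutes the other positive roots, and their pairings with $\alpha^\vee$ sum to 0. So $\ell_k(A')=\ell_k(B)+1$.

**Activity is a Bruhat cover.** Choose a rational point $p$ in the relative interior of the common facet of $A$ and $B$. Then $p_\alpha=a_\alpha(A)$, while $p_\gamma\notin\mathbb Z$ for positive $\gamma\ne\alpha$. Choose also a rational point $p^+\in B$.

Let $wC_0$ be the $k$-alcove containing $B$. Put $y=s_\beta w$ and $p'=s_\beta p=p+m\alpha$. Then $(p,w)$, $(p^+,w)$ and $(p',y)$ are pairs, with alcoves $A$, $B$ and $A'$.

Translate the whole configuration by $-Nk\xi$, with $N$ so large that all three pairs are deep, and keep the same notation. This preserves $m$ and activity. The inversions of $w$ of the form $\alpha+j\delta$ are those with $0\le j\le-n$. In particular $\beta\in\operatorname{Inv}(w)$, so $y<w$. Counting inversions gives
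$$\ell(w)=|\Phi^+|-\ell_k(B),\qquad\ell(y)=|\Phi^+|-\ell_k(A').$$
So the crossing is active if and only if $y\lessdot w$.

**The active case.** We apply Lemma 3 with $\mu=\hat p$, for which $-\langle\mu,\beta^\vee\rangle=m$. By the choice of $p$, every other inversion pairing integrally with $\mu$ has the form $\beta-i\delta$ with $i\ge1$.

Take $\eta=s_\beta\widehat{p^+}$. Then $m-1<\langle\eta,\beta^\vee\rangle<m$. Since $1\le m\le k_\alpha$, this gives
$$\langle\eta,\beta^\vee\rangle>0,\qquad\langle\eta,(\beta-i\delta)^\vee\rangle<0\quad(i\ge1).$$
By Lemma 3, $F_y(\widehat{p'})=\{f^{[m]}:f\in F_w(\hat p)\}$.

For $h\in H$, the value $f^{[m]}(h\dot y)$ is the coefficient of $s^m$ in $f(he_\beta(s)\dot w)$. Therefore
$$\langle u\,x_\alpha(-n)^m,f\rangle=m!\,\langle u,f^{[m]}\rangle\qquad(u\in U(\mathfrak n[t])).$$
It follows that $u\,x_\alpha(-n)^m\in J(p,w)$ if and only if $u\in J(p',y)$.

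This holds for every large $N$. Returning to the original configuration, Proposition 7 gives
$$u\,x_\alpha(-n)^m\in I(A)\iff u\in I(A')\qquad(u\in U).$$
So the map $W(A')\to W(A)$ is well defined and injective. By (6), its cokernel is $W(B)$.

**The inactive case.** Work again in the translated configuration. The root $\alpha$ is not simple. By Lemma 4, a cover $s_{\alpha+j\delta}w\lessdot w$ would force $\alpha+j\delta=\beta$. But $s_\beta w$ is not covered by $w$. So every cover has the form $s_{\gamma+j\delta}w$ with $\gamma\neq\alpha$.

For such $\gamma$ we have $\lceil p_\gamma\rceil=\lceil p^+_\gamma\rceil$. Hence $\lfloor D_w(\hat p)\rfloor=\lfloor D_w(\widehat{p^+})\rfloor$, and so $J(p,w)=J(p^+,w)$. This holds for every large $N$, so Proposition 7 gives $I(A)=I(B)$. ∎

**Remark.** Every $W(A)$ is a subquotient of a standard module. Indeed, $A$ has a vertex $\lambda\in P$, and $a_\alpha(A)\in\{\lambda_\alpha,\lambda_\alpha+1\}$ for all $\alpha$. By Theorem A and the computation proving (6), $W(A)$ is the quotient of $W(\lambda)$ by the sum of the subspaces $W(\lambda+m_\alpha(A_\lambda)\alpha)$, taken over the roots with $a_\alpha(A)=\lambda_\alpha+1$.

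### Proof of Theorem C

Fix $i$, and let $A_0=B_0,\dots,B_{l_i}=A_{\omega_i}$ be the alcoves of the chosen chain. Put $\psi_j(\lambda)=\chi_{\lambda+B_j}$. Theorem B, applied to the crossings $\lambda+c_{i,j}$, says that
$$\psi_j=(1-T_{c_{i,j}})\psi_{j-1}.$$
This gives the first equation in (3). The second follows from (2), with $\xi$ the $i$th fundamental coweight.

Let $\psi$ be the difference of two normalized solutions. We show that its coefficients vanish, by induction on the height of $\nu=\sum_i\nu_i\alpha_i$. The case $\nu=0$ is the normalization.

Let $\nu\ne0$, and let $b_\lambda\in\mathbb C((q))$ be the coefficient of $z^\nu$ in $\psi(\lambda)$. Each $T_c$ strictly raises the charge. So the first equation and the inductive hypothesis give $b_{\lambda+\omega_i}=b_\lambda$ for all $\lambda$ and $i$. The second equation then gives $b_\lambda=q^{\nu_i}b_\lambda$. Some $\nu_i$ is nonzero, so $b_\lambda=0$. ∎

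### Proof of Theorem D

We prove a stronger statement. For all $\lambda\in P$ and $j\ge0$, the monomials of charge $\nu$ attached to $\lambda$-admissible sequences with all entries greater than $j$ give a basis of the charge $\nu$ part of $W(\lambda+B_j)$. We use induction on the height of $\nu$. The case $\nu=0$ is clear.

Let $\nu\neq0$. For $i\ge j$, let $K_i$ be the kernel of $W(\lambda+B_j)\to W(\lambda+B_i)$, so that $K_j=0$. By (R1), any homogeneous element of $U$ of nonzero charge lies in $I(\lambda+B_i)$ for large $i$. So the $K_i$ exhaust the charge $\nu$ part.

By Theorem B, $K_i/K_{i-1}=0$ if $\lambda+c_i$ is inactive. If it is active with data $(n,m)$, then right multiplication by $x_{\gamma_i}(-n)^m$ identifies $W(\lambda+m\gamma_i+B_{i-1})$ with $K_i/K_{i-1}$.

By induction, the part of $W(\lambda+m\gamma_i+B_{i-1})$ of charge $\nu-m\gamma_i$ has a basis indexed by the $(\lambda+m\gamma_i)$-admissible sequences of that charge with entries at least $i$. Prefixing $i$ turns these into exactly the $\lambda$-admissible sequences of charge $\nu$ with $j_1=i$. Taking the union over $i>j$ proves the statement.

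The case $j=0$, together with Theorem A, is Theorem D. ∎
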